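\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\ls}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fd{\mathfrak d}\def\fe{\mathfrak e}
\def\ff{\mathfrak f}\def\fk{\mathfrak k}\def\fn{\mathfrak n}\def\fp{\mathfrak p}
\def\fq{\mathfrak q}\def\fs{\mathfrak s}\def\ft{\mathfrak t}\def\fu{\mathfrak u}
\def\fw{\mathfrak w}\def\fz{\mathfrak z}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cJ{\mathcal J}\def\cK{\mathcal K}
\def\cP{\mathcal P}\def\cR{\mathcal R}\def\sT{\mathsf T}

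\begin{document}

\title[Large data scattering for Klein-Gordon in 2D]
{Large data scattering for the radial defocusing Klein-Gordon equation in two dimensions in the whole short range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing Klein-Gordon equation with nonlinearity $|u|^{p-1}u$ in two space dimensions, below the mass-critical power $p=3$. We prove that for every $2<p<3$, all radial solutions with compactly supported data of finite energy scatter in the energy space. The data may be complex-valued and of any size. The range is optimal, since no nonzero solution scatters for $p\le2$. The main step is an approximate pseudo-conformal conservation law on hyperboloids.
\end{abstract}

\section{Introduction}

We consider the Cauchy problem for
\begin{equation}\label{KG}
(\square+1)u+|u|^{p-1}u=0,\qquad (t,x)\in\R^{1+2},
\end{equation}
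where $u$ is complex-valued and $1<p<3$. It is globally well-posed in $H^1\times L^2$. Our aim is to decide for which $p$ its large solutions behave like free ones.

Free solutions decay like $t^{-1}$, so the expected threshold is $p=2$. Its critical role goes back to Glassey \cite{Gl} and Matsumura \cite{Ma}. For $p=2$, small solutions with a logarithmic phase correction were constructed by Masaki and Segata \cite{MS} in the real case, and by Masaki, Segata and Uriya \cite{MSU} in the complex case. For $p>2$, Hayashi and Naumkin \cite{HN} proved scattering for small weighted data. The corresponding small data result in three dimensions was completed recently by Sasaki \cite{Sa}.

For large data, scattering is known for $p>3$ by Nakanishi \cite{Na}, and for $p=3$ and real solutions by Killip, Stovall and Visan \cite{KSV}. See \cite{Br,CGM} for higher dimensions. We know of no published large data scattering theorem for \eqref{KG} with any $p<3$, even for radial data. For the Schr\"odinger equation, by contrast, Tsutsumi and Yajima \cite{TY} covered the whole short range in 1984. Their proof rests on conservation of mass and on the pseudo-conformal law \cite{GV}. Equation \eqref{KG} has neither, because its nonlinearity can convert rest energy into kinetic energy. We show that for radial solutions this conversion is too weak to matter, all the way down to the quadratic power.

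\subsection{Main result}
We say that $u$ \emph{scatters} as $t\to\pm\infty$ if there is a solution $u_\pm$ of $(\square+1)u_\pm=0$ such that
\[
\|u(t)-u_\pm(t)\|_{H^1}+\|\pa_tu(t)-\pa_tu_\pm(t)\|_{L^2}\to0 .
\]

\begin{theorem}\label{T}
Let $u$ be the solution of \eqref{KG} with radial, compactly supported data in $H^1(\R^2)\times L^2(\R^2)$.
\begin{enumerate}
\item If $2<p<3$, then $u\in L^{p+1}(\R^{1+2})$, and $u$ scatters in both time directions.
\item If $1<p\le2$ and $u\ne0$, then $u$ scatters in neither direction.
\end{enumerate}
\end{theorem}

\begin{remark}
The new assertion is (1). Part (2) is the classical argument of \cite{Gl}, which we include to cover the energy class.
\end{remark}

\begin{remark}
We do not treat nonradial data. Nor do we prove modified scattering for large data at $p=2$. The proof gains a factor $|u|^{p-2}$, and this gain disappears at the quadratic power.
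\end{remark}

We identify $\mathbb C$ with $\R^2$. From now on $i$ and $\Re$ refer to the complexification $\mathbb C^2$. We put
\[
q=p-1,\qquad f(u)=|u|^qu,\qquad F(u)=|u|^{p+1}/(p+1),
\]
and assume $1<q<2$ except in the proof of (2).

Section \ref{S2} introduces the pseudo-conformal law, and Section \ref{S3} derives Theorem \ref{T} from it. Section \ref{S4} exhibits the cancellations in the nonlinearity. Section \ref{S5} combines them with space-time estimates to prove the law. Two linear lemmas are proved in the appendices.

\section{A pseudo-conformal law}\label{S2}

\subsection{Hyperbolic coordinate}
After a time translation, the data are given at a time $t_*>1$, and $u$ is supported in $t-|x|\ge1$ for $t\ge t_*$. As in the small data theory \cite{De,LS,MSU}, write
\[
t=\rho\cosh\sigma,\qquad |x|=\rho\sinh\sigma .
\]
Let $H_\rho$, $\rho\ge t_*$, be the hyperboloid, with its induced measure $dS$. We regard $\sigma$ as $|y|$ with $y\in\R^2$, and set $V=\rho(\sinh\sigma/\sigma)^{1/2}u$. A similar flattening is used for the wave equation in \cite{Sh}. Then
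\begin{equation}\label{V}
\ddot V+\omega^2V=-\rho^{-q}\kappa_0f(V)-\rho^{-2}WV=:-N,\qquad \omega=(1-\rho^{-2}\Delta_y)^{1/2},
\end{equation}
where a dot denotes $\pa_\rho$ and
\[
\kappa_0=\Big(\frac\sigma{\sinh\sigma}\Big)^{q/2},\qquad W=\frac14+\frac1{4\sigma^2}-\frac1{4\sinh^2\sigma}.
\]
Both coefficients are positive and smooth, and are bounded with all derivatives. Let $\cP=\rho^{-q}\int\kappa_0F(V)dy=\int_{H_\rho}F(u)dS$. The energy
$\mathcal E=\frac12\|\dot V\|_2^2+\frac12\|\omega V\|_2^2+\frac12\rho^{-2}(WV,V)+\cP$ is finite, and
\begin{equation}\label{mono}
\rho\,\dot{\mathcal E}\le-\rho^{-2}\|\nabla V\|_2^2-q\cP .
\end{equation}
Implicit constants may depend on $p$ and $\mathcal E(t_*)$.

We subtract the rest energy, as in the nonrelativistic limit \cite{MN}, and average the potential energy over one period:
\begin{gather*}
\cK=\tfrac12((\omega^2-\omega)V,V)+\tfrac12((1-\omega^{-1})\dot V,\dot V),\qquad \cJ=((\omega-1)V,V),\\
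\cP^*(\rho)=\frac1\pi\int_\rho^{\rho+\pi}\cP,\qquad \cG=\cK+\cP^* .
\end{gather*}
Note that $\rho^{-2}\|\nabla V\|_2^2\ls\cK$. By the Gagliardo--Nirenberg inequality,
\begin{equation}\label{GN}
\cP+\|N\|_2\ls\cK^{q/2}+\rho^{-2}.
\end{equation}

\begin{proposition}\label{P}
There are $\delta_0,G_*>0$ with the following property. Let $I=[t_1,t_2]\subset[T,2T]$, and suppose that $\cK\le G_0$ on $I$, where $T^{-1}\le G_0\le G_*$. Then
\begin{equation}\label{law}
\Big|\cG(t_2)-\cG(t_1)+\int_I\big(\cG+\cJ+(q-1)\cP^*\big)\frac{d\rho}\rho\Big|\ls G_0^{1+\delta_0}.
\end{equation}
\end{proposition}

\subsection{An observation}
Put $\Gamma=\dot\omega\omega^{-2}+\rho^{-1}(1-\omega^{-1})$. Since $\rho\omega\dot\omega=1-\omega^2$,
\begin{equation}\label{Kdot}
\dot\cK+\frac{\cK+\cJ}\rho=-(N,(1-\omega^{-1})\dot V)+\tfrac12\big[(\Gamma\dot V,\dot V)-(\Gamma\omega^2V,V)\big].
\end{equation}
The bracket equals $\pa_\rho(\Gamma\dot V,V)-(\dot\Gamma\dot V,V)+(\Gamma N,V)$, so its integral over $I$ is $O(G_0^{(q+1)/2})$. The difficulty is the first term on the right.

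After removing the potential energy, this term has two parts. One is cubic in spatial differences of $V$. The other describes fast waves crossing a slow background. Taking absolute values loses too much, because a radial solution may concentrate on a thin ring for a long time. But both parts have mean zero when the solution is a sum of two plane waves, one of them at rest. An interaction inequality bounds the distance from such configurations by $G_0^{3/4}$ in a space-time norm, and a Morawetz estimate bounds the remaining factor by $G_0^{1/4}$. The product is of size $G_0$, and $|u|^{p-2}$ supplies the gain.

\section{Reduction to the pseudo-conformal law}\label{S3}

In this section we assume Proposition \ref{P}.

\subsection{Decay and convergence on hyperboloids}
\begin{lemma}\label{Ldecay}
$\cG(\rho)\ls\rho^{-1}$ for large $\rho$, with a constant depending on $u$, and $\int_{t_*}^\infty(\cJ+\cP)d\rho<\infty$.
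\end{lemma}
\begin{proof}
By \eqref{mono}, $\int_T^{2T}(\rho^{-2}\|\nabla V\|_2^2+\cP)=o(T)$. Pairing \eqref{V} with $(1-\omega^{-1})V$ gives the same for the second term of $\cK$. So $\cG(T)$ is arbitrarily small for some arbitrarily large $T$.

For such $T$ put $G_0=2(\cG(T)+T^{-1})$. By \eqref{law} and continuity, $\cG\le G_0$ on $[T,2T]$. Since \eqref{law} holds on all subintervals, we may integrate it against the weight $\rho$:
\[
2T\cG(2T)+\int_T^{2T}(\cJ+(q-1)\cP^*)d\rho\le T\cG(T)+CTG_0^{1+\delta_0}.
\]
Thus $g_j=2^jT\cG(2^jT)+1$ satisfies $g_{j+1}\le g_j(1+C(g_j/2^jT)^{\delta_0})$. By induction $g_j\le2g_0$, and the errors are summable.
\end{proof}

\begin{lemma}\label{Lprofile}
$a(\rho)=\frac12e^{i\rho}(V+i\dot V)$ converges in $L^2(\R^2)$ to a limit $a_\infty$.
\end{lemma}
\begin{proof}
We adapt the argument of \cite{TY}. Since $\dot a=\frac i2e^{i\rho}(\rho^{-2}\Delta V-N)$,
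\begin{equation}\label{adot}
|(\dot a,g)|\ls\frac{\cJ^{1/2}}\rho\|\omega^{1/2}\nabla g\|_2+\frac{\|g\|_2}{\rho^2}+\cP^{\frac p{p+1}}\Big(\rho^{-q}\int\kappa_0|g|^{p+1}\Big)^{\frac1{p+1}}.
\end{equation}
This is integrable for $g\in C_c^\infty$, so $a$ has a weak limit $a_\infty$. Also $\|a\|_2$ converges, because $2\|a\|_2^2=\mathcal E+o(1)$.

Choose $s_n\to\infty$ such that $s(\cJ+\cP)(s)\to0$ along both $s=s_n$ and $s=s_n+\pi/2$. For these $s$, let $g$ be $V(s)$ mollified at scale $s^{-1/2}$ by a compactly supported kernel. Then, for $\rho\ge s$,
\[
\|g-V(s)\|_2^2\ls s\cJ(s),\quad \|\omega^{1/2}\nabla g\|_2\ls s^{1/2},\quad\int\kappa_0|g|^{p+1}\ls s^q\cP(s).
\]
Integrating \eqref{adot} over $[s,\infty)$ gives $(a_\infty-a(s),V(s))\to0$. Now $V(s)=2\Re(e^{-is}a(s))$. Together with weak convergence, this gives $\Re(e^{-is}(a_\infty-a(s)))\to0$ in $L^2$.

Finally, $\omega^{-1}\dot a$ and $(1-\omega^{-1})a$ tend to zero in $L^2$, so $a(s_n+\pi/2)-a(s_n)\to0$. Hence $a(s_n)\to a_\infty$. Convergence of the norm finishes the proof.
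\end{proof}

\subsection{Energy near the light cone}
Write $u'=\rho^{-1}\pa_\sigma u$. The conserved energy of \eqref{KG} is $E[u]=\int_{H_\rho}\mathcal T\,dS$, where
\[
\mathcal T=\cosh\sigma\big[\tfrac12(|u_\rho|^2+|u'|^2+|u|^2)+F\big]-\sinh\sigma\ u_\rho\cdot u' .
\]
\begin{lemma}\label{Ltight}
$E[u]=2\int\cosh|y|\,|a_\infty|^2dy$.
\end{lemma}
\begin{proof}
By the previous lemmas it suffices to prove
\begin{equation}\label{tight}
\lim_{Y\to\infty}\limsup_{\rho\to\infty}\int_{H_\rho\cap\{\sigma\ge Y\}}\mathcal T\,dS=0.
\end{equation}

We first show that the energy in a strip $\Sigma=\{t-|x|\le K,\ t\ge2K\}$, $K\ge t_*$, tends to zero as $t\to\infty$. The flux through outgoing cones gives $u\in L^2(\Sigma)$. The radial Sobolev inequality gives $|u|\ls t^{-1/2}$ on $\Sigma$. Since $q>1$, we get $1_\Sigma f(u)\in L^1_tL^2_x$. By finite propagation speed, $u$ agrees on $\Sigma$ with a function that scatters. For free solutions the claim holds by density and stationary phase.

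Next let $\chi(\sigma)$ be a cutoff which is $0$ for $\sigma\le Y-1$ and $1$ for $\sigma\ge Y$. Local conservation of energy gives
\[
\pa_\rho\int\chi\mathcal T\,dS=-\frac1\rho\int\chi'\Big(\cosh\sigma\,u_\rho\cdot u'-\sinh\sigma\big[\tfrac12(|u_\rho|^2-|u|^2+|u'|^2)-F\big]\Big)dS .
\]
Let $\rho\ge\rho_Y:=Ke^Y$. We have $\int|u'|^2dS+\cP^*\ls1/\rho$ and $\mathcal T\gtrsim e^\sigma(|u|^2+|u_\rho-u'|^2)$. Hence $e^Y\int|\chi'|(|u|^2+|u_\rho|^2)dS\ls1$. So all terms except $|u_\rho|^2-|u|^2$ contribute $O(K^{-1/2})$ on $[\rho_Y,\infty)$. That term does too, after an integration by parts based on
\[
\pa_\rho\int g\,u\cdot u_\rho\,dS=\int g\big(|u_\rho|^2-|u|^2-|u'|^2-|u|^{p+1}\big)-\rho^{-1}g_\sigma\,u\cdot u'\,dS
\]
with $g=\chi'\sinh\sigma$.

On $H_{\rho_Y}\cap\operatorname{supp}\chi$ we have $t-|x|\le eK$ and $t\ge\rho_Y$. By the first step and the energy inequality, $\int_{H_{\rho_Y}}\chi\mathcal T\,dS\to0$ as $Y\to\infty$. So the limit in \eqref{tight} is $O(K^{-1/2})$ for every $K$.
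\end{proof}

\subsection{Proof of Theorem \ref{T}}
(1) The part of the support of $u$ with $t\ge t_*\ge\rho$ is bounded, and $dx\,dt=dS\,d\rho$. So Lemma \ref{Ldecay} gives $u\in L^{p+1}(\{t\ge t_*\})$.

Let $\alpha\in C_c^\infty(\R^2;\mathbb C^2)$ be radial. By stationary phase there is a free solution $v$, with Fourier data in $C_c^\infty$, whose profile in the sense of Lemma \ref{Lprofile} is $\alpha$. Its free energy is $E_0[v]=2\int\cosh|y|\,|\alpha|^2$, and $\pa_tv\in L^{p+1}_{t,x}$.

Let $E_0[u,v]$ be the associated bilinear form. The divergence of its current is a multiple of $f(u)\cdot\pa_tv\in L^1_{t,x}$. So $E_0[u,v]$ has the same limit along flat time slices as along hyperboloids, namely $2\Re\int\cosh|y|\,a_\infty\cdot\bar\alpha$. By Lemma \ref{Ltight},
\[
\limsup_{t\to\infty}E_0[u-v](t)\le2\int\cosh|y|\,|a_\infty-\alpha|^2dy .
\]
The right side is arbitrarily small. Hence $u(t)$, pulled back by the free flow, is Cauchy in the energy space. Negative times are symmetric.

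(2) Suppose that $u\neq0$ scatters as $t\to\infty$. Then
$tu(t,t\xi)=2\Re(\beta(\xi)e^{-it\sqrt{1-|\xi|^2}})+o(1)$ in $L^2_\xi$, for some $\beta\neq0$ supported in the unit disk. Let $v$ be a smooth free solution with an amplitude $\alpha\in C_c^\infty(\{|\xi|<1\})$ in place of $\beta$. Since $f:L^2\to L^{2/p}$ is locally Lipschitz,
\[
t^q\int f(u)\cdot v\,dx\to\frac1{2\pi}\int\!\!\int_0^{2\pi}f(2\Re(\beta e^{i\theta}))\cdot2\Re(\alpha e^{i\theta})\,d\theta\,d\xi .
\]
The inner integral is linear in $\alpha(\xi)$, and is positive if $\alpha(\xi)=\beta(\xi)\ne0$. So the limit is nonzero for some $\alpha$. As $q\le1$, the bounded quantity $\int(u_t\cdot v-u\cdot v_t)dx$ diverges, which is absurd. \qed

\section{Local analysis of the nonlinearity}\label{S4}

\subsection{Rescaling and local sizes}
The rest of the paper proves Proposition \ref{P}. The original variables are no longer needed. We write $t$ for $\rho$, and put $U(t,x)=T^{-1}V(t,x/T)$ and $r=|x|$. Then
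\begin{equation}\label{U}
\ddot U-c^2\Delta U+U=-N,\qquad N=\kappa f(U)+t^{-2}W(x/T)U,
\end{equation}
with $c=T/t$ and $\kappa=c^q\kappa_0(x/T)$. Now $\omega=(1-c^2\Delta)^{1/2}$, and the functionals of Section \ref{S2} keep their form.

Outside $[T/2,4T]$ we freeze $t$ in the coefficients, smoothly on the scale $T$, and solve \eqref{U} on all of $\R$. The energy stays bounded, $c\sim1$, and each derivative of a coefficient gains $T^{-1}$. By approximation we may assume that $U$ is an $H^2$ solution.

Let $\Delta_hg=g(\cdot+h)-g$ denote a spatial difference. For large $m$ we have $\|U\|_m^q\ls\cK^{1/2}$, so $\|\Delta_hf(U)\|_2\ls\cK$ for $|h|\le1$. Differentiating $\cK$ then gives $|\dot\cK|\ls(\cK+T^{-1})^{3/2}$. Therefore
\begin{equation}\label{grow}
\cK(t)\ls G_0\big(1+G_0^{1/2}\operatorname{dist}(t,I)\big)^2+1_{\{\operatorname{dist}(t,I)\ge G_0^{-1/2}/C\}}\ls G_0\jb{\operatorname{dist}(t,I)}^2 .
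\end{equation}
Fix $\nu\in(2/q,\,4/q-1)$, then a small $\delta>0$ depending on $q$ and $\nu$, and put
\[
G=G_0^{1-\delta/2}.
\]
It suffices to prove \eqref{law} with the error $G^{1+\delta}$.

Let $Q$ be a smooth radial multiplier in $x$, with symbol $1$ for $|\xi|\le1/2$ and $0$ for $|\xi|\ge1$. Put
\[
P=1-Q,\qquad\phi=\nabla QU,\qquad\psi=PU,\qquad\Phi=(\phi,\psi).
\]
For $z=(t,x)$ let $[g](z)^2=\int_{\R^3}\jb{z-z'}^{-20}|g(z')|^2dz'$. We use the local sizes
\begin{align*}
\fu&=[U]+[\nabla U],&\fp&=[\Phi]+[\nabla\Phi]+\fu^p+\fu/T,\\
\ff&=[\nabla\psi]+\fu^q\fp+\fp/T,&\fq&=[\nabla\Phi]+\fu^p+\fp/\jb r+\fp/T,
\end{align*}
and $\fk=\fu^{q-1}$. They are radial, and comparable to constants on unit balls. They satisfy $\ff\ls\fq\ls\fp\ls\fu\ls1$, $|\nabla\fu|\ls[\nabla U]\ls\fp$ and $|\nabla\fp|\ls\fq$. By \eqref{grow}, the Gagliardo--Nirenberg inequality and radial symmetry,
\begin{equation}\label{size}
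\|\fu\|_{L^2_x}\ls1,\quad\|\fp\|_{L^2_x}^2+\jb r\fp^2+\fu^2\ls G,\quad\jb r\fu^2\ls G^{1/2},\quad\fk\ls G^\delta\jb r^{-2\delta}
\end{equation}
whenever $\operatorname{dist}(t,I)\le G^{-1/2}$.

Given a base point $z_0$ and a number $\fa$, we write $g\prec_m\fa$ if
\[
\|g\|_{L^m(B(z,1))}\le C\fa\jb{z-z_0}^C\quad\text{for all }z\in\R^3,
\]
and we abbreviate $\prec_2$ to $\prec$. Local sizes are evaluated at $z_0$. A Fourier multiplier is \emph{admissible} if its symbol is bounded with all derivatives. Such multipliers are bounded on polynomially weighted $L^2$, so they preserve $\prec$. We write $\pa$ for any first derivative in $(t,x)$. If $g,\pa g\prec\fa$, then $g\prec_6\fa$. If $\pa g\prec\fa$, then $g-\text{const}\prec_6\fa$. Shifts cost polynomial factors, which are always absorbed by rapidly decreasing kernels or coefficients.

Let $\omega_0=\omega(t_0)$ and $Z_+=\frac12(Z+i\omega_0^{-1}\dot Z)$, so that $Z=2\Re Z_+$. Let $h(\tau)$ be smooth, equal to $1$ for $\tau\le-\frac12$ and to $0$ for $\tau\ge\frac12$. If $(\pa_t^2+\omega_0^2)Z=\omega_0g$, then
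\begin{equation}\label{half}
(\pa_t+i\omega_0)Z_+=\tfrac i2g,\qquad Z_+-h(D_t)Z=m(D)g,
\end{equation}
where $m$ and all its derivatives are $O((\omega_0+|\tau|)^{-1})$. In particular, $\dot Z$ is obtained from $Z,\nabla Z,g$, and $Z$ from $\dot Z,g$, by admissible multipliers.

\begin{lemma}\label{Lloc}
At every base point the following hold.
\begin{enumerate}
\item $U,\pa U\prec\fu$. Moreover $U\prec\fu$ in $L_t^\infty H^1_x$, hence in $L^\infty$ on $r\ge1$.
\item $\omega_0^{-1}(\pa_t^2+\omega_0^2)U\prec\fu^p+\fp/T$, and $\nabla Qf(U),\,Pf(U)\prec\fu^q\fp$.
\item $(\pa_t^2-c^2\Delta+1)\Phi+\kappa\,(\nabla Qf(U),Pf(U))\prec\fp/T$.
\item $\Phi,\pa\Phi\prec\fp$, and $\psi,\pa\psi\prec\ff$.
\end{enumerate}
\end{lemma}
\begin{proof}
The energy bound gives $f(U)\prec\fu$. So (1) follows from \eqref{half}, the local energy inequality and the radial Sobolev inequality. Then $f(U)\prec\fu^p$ and $\Delta_hf(U)\prec\fu^q\fp$, which gives (2). Commuting $\kappa$ with $Q$ costs $\fu^p/T$, which gives (3). Finally (4) follows from \eqref{half}.
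\end{proof}

\subsection{Decomposition of the nonlinearity}
Define the Taylor remainder and the error of the trapezoid rule,
\begin{align*}
B(v,w)&=f(v+w)-f(v)-f'(v)w,\\
Z_F(v,w)&=(f(v)+f(w))\cdot(w-v)-2(F(w)-F(v)).
\end{align*}
For arguments of size $O(\fu)$ we have $|f''|\ls\fk$, and hence
\begin{equation}\label{taylor}
|B|\ls\fk|w|^2,\quad|\nabla B|\ls\fk|w|,\quad|Z_F|\ls\fk|v-w|^3,\quad|\nabla Z_F|\ls\fk|v-w|^2 .
\end{equation}
As in \cite{CET}, the commutator $\cR=Qf(U)-f(QU)$ is quadratic in differences. With $\check Q$ the kernel of $Q$,
\begin{equation}\label{CETf}
(\cR,\nabla\cR)=\int(\check Q,\nabla\check Q)(h)\,B\big(QU,\,U(\cdot-h)-QU\big)\,dh .
\end{equation}
Thus $\cR\prec\fk\fp^2$ and $Pf(U)=f(U)-f(QU)-\cR\prec\fu^q\ff+\fk\fp^2$.

Put $\cF=F(U)-F(QU)-f(QU)\cdot\psi$. By convexity, $0\le\cF\le|\psi||f(U)-f(QU)|$. The errors in the conservation of energy and momentum for $\phi$ and $\psi$ are
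\begin{align*}
D^\phi_\pa&=\nabla Qf(U)\cdot\pa\phi,\\
D^\psi_\pa&=Pf(U)\cdot\pa\psi-\pa\cF=-B(QU,\psi)\cdot\pa QU-\cR\cdot\pa\psi .
\end{align*}
We write $D_t$ and $D_x$ for their time and space components.

Next we split the multiplier $1-\omega^{-1}$ in \eqref{Kdot}. Let $a(\tau)$ now denote a smooth, odd, $2$-periodic function with $a(\tau)=\tau-1$ for $|\tau-1|\le\frac12$. Write $a(\tau)=2\sum_{n\ge1}c_n\sin n\pi(\tau-1)$. The $c_n$ decrease rapidly, and $2\pi\sum nc_n=1$. Put
\[
\sT_ng(t)=(-1)^ng(t+n\pi),\qquad A=\sum_{n\ge1}c_n(\sT_n-\sT_{-n})=ia(D_t),\qquad b=1-\frac{1+a(\omega)}\omega .
\]
On $I$ we have $b=bP$, and
\begin{equation}\label{fast}
Pf(U)\cdot b\dot\psi=\pa_t\cF+D^{\rm c}+D^{\rm p},
\end{equation}
where
\[
D^{\rm c}=-\cR\cdot b\dot\psi,\qquad D^{\rm p}=(f(U)-f(QU))\cdot(b-1)\dot\psi-B(QU,\psi)\cdot Q\dot U .
\]
Finally, let $\chi$ be a cutoff which is $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Let $U^\theta$ be obtained from $U$ by the time multiplier $e^{i\theta\operatorname{sgn}\tau}\chi(|\tau|-1)$. Define
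\[
\operatorname{Tr}(g)=\sum_{n\ge1}c_nZ_F(g,\sT_ng),\qquad D^{\rm s}=\operatorname{Tr}(U)-\frac1{2\pi}\int_0^{2\pi}\operatorname{Tr}(U^\theta)\,d\theta .
\]
By \eqref{half}, $(\pa_t+i)QU_+\prec\fq$. Together with $\psi\prec_6\fq$ this gives
\begin{equation}\label{shift}
(\sT_n-1)U\prec_6\fq .
\end{equation}
Hence all these densities are $\prec_1\fu^q\fp^2$, and more precisely
\begin{equation}\label{abs}
D^\psi_x,\ D^{\rm c}\prec_1\fk\fp^2\ff,\qquad D^{\rm p}\prec_1\fu^q\ff^2,\qquad D^\psi_t\prec_1\fu^q\fp\ff .
\end{equation}

\subsection{Cancellation near plane waves}
Fix a radial Schwartz function $\varphi$ on $\R^3$ with $\hat\varphi=1$ on $B(0,\frac18)$ and $\hat\varphi=0$ outside $B(0,\frac14)$. Write $\bar D=\varphi*D$. Put
\[
\eps(t)=T^{-1}+\jb{t-t_1}^{-2}+\jb{t-t_2}^{-2},\qquad\fw=\jb r^{-1}+\eps,
\]
so that $\int_I\eps\,dt\ls1$. Put also $\fe_U=\fu^p+\fw\fu$ and $\fe_\Phi=\fu^p+\fw\fp$.

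Let $t_0\in I$, and rotate so that $z_0=(t_0,r_0,0)$. Let $Z$ be $U$ or $\Phi$. We call $\fb_Z=\fz_0\fd_0$ a \emph{defect} of $Z$ at $z_0$ if
\[
\pa Z\prec\fz_0+\fe_Z,\qquad\pa_eZ\prec\fd_0+\fe_Z
\]
for some $\pa_e=e_0\pa_t+e_1\pa_{x_1}$ with $|e|=1$. Here we require $\fd_0\le\fz_0\ls\fu$ for $Z=U$, and $\fd_0\le\fz_0\ls\fp$ for $Z=\Phi$. Let $Q_\eta$ be the multiplier with symbol $Q(\xi/\eta)$, where $\eta>0$ is a constant.

\begin{proposition}\label{Pnull}
For any defects $\fb_U,\fb_\Phi$ we have, at $z_0$,
\begin{align}
|\bar D^\phi_\pa|+|\bar D^\psi_\pa|&\ls\fk\fp(\fb_U+\fu\fe_U),\label{n1}\\
|\bar D^\psi_x|+|\bar D^{\rm c}|&\ls\fk\fp(\fb_\Phi+\fp\fe_\Phi)+\eps\fu^q\fp^2,\label{n2}\\
|\bar D^{\rm s}|&\ls\fk\fq(\fb_\Phi+\fq\fe_\Phi).\label{n3}
\end{align}
If $Q_\eta U_+\prec_3\fu_0$ and $\psi,(b-1)\dot\psi\prec_6\ff_0$, with $b$ frozen at $t_0$, then $\bar D^{\rm p}$ obeys \eqref{n2} with the additional term $\fk\fu_0\ff_0^2$.
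\end{proposition}

To lighten the notation we take $c(t_0)=1$. The values $c(t_0)\in[\frac12,1]$ change only constants. The next lemma is proved in Appendix \ref{AA}. In it, $m$ runs over admissible multipliers in $x$.

\begin{lemma}\label{Lwave}
Let $Z$ be $U$ or $\Phi$, and suppose that $\pa Z\prec\fz$ and $\pa_eZ\prec\fd$, where $\fe_Z\le\fd\le\fz$. There are numbers $\fd\le\ft\le\fs\le\fz$ with $\fs^2\ft=\fz^2\fd$, and a function
\[
U'_+=\alpha_0e^{-it}+\alpha_1e^{i(kx_1-\jb kt)},\qquad k\ne0,
\]
such that $m(U_+-U'_+)\prec_3\ft$. If $Z=U$, then $\alpha_0=0$ and $|\alpha_1|\ls\fs$. If $Z=\Phi$, then $|k||\alpha_1|/\jb k\ls\fs$. If $|e_0|\le|e_1|/2$, then $\ft\ls\fd$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{Pnull}]
Freezing $b$ at $t_0$ costs $T^{-1}\fu^q\fp^2$. Put $\fz=\fz_0+\fe_Z$ and $\fd=\fd_0+\fe_Z$. Let $U'=2\Re U'_+$ be given by Lemma \ref{Lwave}. It satisfies $U'\prec_\infty\fu$.

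\emph{Step 1: $\bar D[U']=0$ for every density.}
Write $U'=U_0(\theta_0)+U_1(\theta_1)$, with $\theta_0=t$ and $\theta_1=\jb kt-kx_1$. Each density is periodic in $(\theta_0,\theta_1)$. Up to derivatives and differences, and after moving multipliers, it is a combination of terms $f(U_0+\lambda U_1)\cdot\pa_{\theta_1}U_1$ with constants $\lambda$. So it has mean zero. For $\operatorname{Tr}$, this is because $Z_F(g,\sT_ng)$ and $f(g)\cdot(\sT_n-\sT_{-n})g$ have the same mean.

The mode $(n_0,n_1)$ has frequency $(n_0+n_1\jb k,-n_1k)$. If $U_0=0$ or $|k|\ge\frac12$, convolution with $\varphi$ removes all nonzero modes. Let $|k|<\frac12$. Then $PU'=0$, so among the densities with $Z=\Phi$ only $D^{\rm s}$ remains. Here $(U')^\theta$ is $U'$ with both angles shifted by $\theta$. Hence the modes with $n_0+n_1=0$ cancel in $D^{\rm s}$. Every other mode with $|n_1k|\le\frac14$ has $|n_0+n_1\jb k|\ge\frac34$.

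\emph{Step 2: comparison.}
Suppose that $mU_+\prec_3\fs_0$ for all $m$, and $mU_+\prec_3\fs_1$ whenever $m(0)=0$, where $\ft\ls\fs_1\ls\fs_0$. By \eqref{taylor}, \eqref{CETf} and H\"older's inequality,
\begin{equation}\label{lip}
|\bar D[U]-\bar D[U']|\ls\begin{cases}\fk\fs_0\fs_1\ft&\text{for }D^\phi_\pa,\ D^\psi_t,\ D^{\rm p},\\ \fk\fs_1^2\ft&\text{for }D^\psi_x,\ D^{\rm c}.\end{cases}
\end{equation}
For $D^{\rm s}$ the bound is $\fk\fs_2^2\ft$, if $(\sT_n-1)U\prec_3\fs_2$ and $\ft\ls\fs_2$.

Two points need comment. In $\cR\cdot\pa\psi$ and $\cR\cdot b\dot\psi$, we write the last factor as $g_0+\dv g$, with $g_0,g$ of the form $\Re(mPU_+)$, and integrate by parts. Also, $U$ need not be bounded on $r\le1$. There we use $L^6$ for all factors. The rapid decay of $\varphi$ and $\check Q$ gains $\jb{r_0}^{-1}\ls\fd/\fz$ over the absolute bounds, which is acceptable in every case below.

\emph{Step 3: proof of \eqref{n1}.}
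We show the bound $\fk\fp\fz\fd$, with $Z=U$. If $\fd\ge\fp$, the absolute bound $\fk\fz\fp^2$ suffices. Let $\fd\le\fp$. If $|e_0|\le|e_1|/2$, use \eqref{lip} with $\fs_0=\fz$ and $\fs_1=\min(\fp,\fz)$. Otherwise $\pa U\prec\fp$, so we may replace $\fz$ by $\min(\fz,\fp)$ in Lemma \ref{Lwave}, and take $\fs_0=\fs_1=\fs$.

\emph{Step 4: the other bounds.}
Now $Z=\Phi$. Taking $\fs_1=\fs$ gives $\fk\fz^2\fd$, which proves \eqref{n2}. For $D^{\rm p}$ we can take $\fs_0=\fu_0+\fs$. If $\fu_0\le\fs$, use \eqref{lip}. Otherwise use the absolute bound $\fk\fs_0\ff_0^2$.

For $D^{\rm s}$ we show the bound $\fk\min(\fz,\fq)^2\fd$, which implies \eqref{n3}. The proof of \eqref{shift} allows $\fs_2=\min(\fz,\fq)$. If $\fd\ge\fq$, the absolute bound $\fk\fs_2^3$ suffices. If $\fd\le\fq$ and $|e_0|\le|e_1|/2$, use Step 2 with $\ft\ls\fd$. In the remaining case $\pa\Phi\prec\fq$. We replace $\fz$ by $\min(\fz,\fq)$ and take $\fs_2=\fs$.
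\end{proof}

\section{Space-time estimates}\label{S5}

In this section $\iint$ denotes the integral over $I\times\R^2$. The goal is the following estimate.

\begin{proposition}\label{Perr}
$\big|\iint\kappa\,(D^{\rm s}+D^{\rm c}+D^{\rm p})\big|\ls G^{1+\delta}$.
\end{proposition}

If $|I|\le4$ this follows from the absolute bounds, so we assume $|I|\ge4$.

Let $Y$ be bounded and supported in $I\times\R^2$, with $|Y-\varphi*Y|\ls\fw$ there. If $D\prec_1\fn$ at all base points, then
\begin{equation}\label{transfer}
\Big|\iint YD\Big|\ls\iint\big(|\bar D|+\fw\fn\big).
\end{equation}
The tails outside $I$ are covered by the term $\eps$ in $\fw$. For $Y=1_I\kappa$ we may replace $\fw$ by $\eps$.

\subsection{A Morawetz estimate}
If $\ddot Z-c^2\Delta Z+Z=-N_Z$ and $\mathcal X=X\cdot\nabla+\frac12\dv X$, then
\begin{multline}\label{vir}
-\frac d{dt}\int\dot Z\cdot\mathcal XZ=\int c^2\pa_jX_k\,\pa_jZ\cdot\pa_kZ-\frac{c^2}4(\Delta\dv X)|Z|^2\\
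+\int N_Z\cdot\mathcal XZ-\dot Z\cdot\big(\dot X\cdot\nabla Z+\tfrac12(\dv\dot X)Z\big).
\end{multline}
In two dimensions the second term has the wrong sign. We therefore smooth $X$ inside a radius $\ell(t)$ adapted to the solution. Radii of this kind were used for the Schr\"odinger equation by Dodson \cite{Do}. For $s\in I$ let
\begin{gather*}
M(s,R)=\int_{|t-s|\le R}\int_{r\le R}(\fp^2+\fu^{p+1}),\qquad R_*(s)=\max\{R\le T:M(s,R)\le R^{1-\nu}\},\\
\ell(t)^2=\inf_{s\in I}\big(R_*(s)^2+|t-s|\big).
\end{gather*}
By \eqref{size}, $M\ls RG^{1/2}$ for $R\le G^{-1/2}$. Hence $\ell\gtrsim G^{-1/(2\nu)}$. Put
\[
L=(r^2+\ell^2)^{1/2},\qquad\Lambda=L^{-1-\delta},\qquad\Lambda_0=\jb r^{-1-\delta}.
\]
We call $\{r<\ell/4\}$ the \emph{inner region}, and its complement in $I\times\R^2$ the \emph{outer region}. In the outer region $\Lambda\sim\Lambda_0$.

\begin{lemma}\label{Lmor}
$\iint\Lambda(\fp^2+\fu^{p+1})+L^{-3}\fu^2\ls G^{1/2}$.
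\end{lemma}
\begin{proof}
Use \eqref{vir} with $Z=U$ and $X=xL^{-1}(2-L^{-\delta})$. Since $|\pa_t\ell^2|\le1$,
\[
\nabla X\gtrsim\Lambda,\qquad|\dot X|\ls L^{-2},\qquad|\dv\dot X|+|\Delta\dv X|\ls L^{-3}.
\]
The nonlinearity gives $\frac q2\kappa F\dv X-FX\cdot\nabla\kappa$. By \eqref{size} and \eqref{grow}, the following are $O(G^{1/2})$: the boundary terms, the terms with $W$ or $\nabla\kappa$, the integral of $\Lambda\fu^{p+1}$ over $r\ge T$, and the tails of $[\,\cdot\,]$ outside $I$. By Jensen's inequality, $\fu^{p+1}\ls[|U|^{(p+1)/2}]^2+[\nabla U]^2$. So $\mathcal M=\iint\Lambda(\fp^2+\fu^{p+1})$ satisfies
\[
\mathcal M\ls G^{1/2}+\iint L^{-3+\delta}\fu^2,\qquad\iint L^{-3+\delta}\fu^2\ls\mathcal M^{\frac2{p+1}}\Big(\int_I\ell^{-1-\frac4q+5\delta}dt\Big)^{\frac q{p+1}} .
\]

Let $K\le T$ be dyadic. Cover $\{t\in I:K/2\le\ell<K\}$ by intervals from a grid of length $K^2$. Each lies within $K^2$ of some $s\in I$ with $R_*(s)<K$. Then $M(s,K)>K^{1-\nu}$, and $L\le2K$ on the corresponding box. These boxes have bounded overlap, and all but $O(1)$ of them lie over $I$. So there are $O(1+K^{\nu+\delta}\mathcal M)$ intervals.

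We have $\nu+6\delta<4/q-1$ and $K\gtrsim G^{-1/(2\nu)}$. The times with $\ell\ge T/2$ contribute $O(T^{-2})$. Summing in $K$,
\[
\int_I\ell^{-1-\frac4q+5\delta}dt\ls G^{1/2}+o(1)\mathcal M\qquad(G\to0).
\]
For small $G$ the lemma follows.
\end{proof}

\begin{lemma}\label{Linner}
In the inner region,
\begin{equation}\label{in}
\fu^q\ls G^\delta\Lambda,\qquad\fk^2\fp^2\ls G^{\frac12+2\delta}\Lambda\Lambda_0 .
\end{equation}
On all of $I\times\R^2$,
\begin{equation}\label{all}
\jb r^{-1}\fu^q\ls G^\delta\Lambda,\qquad\fu^{2q}\ls G^{\frac12+\delta}\Lambda,\qquad\fk\fe_\Phi\ls G^{\frac12+\delta}(\Lambda_0+\eps).
\end{equation}
\end{lemma}
\begin{proof}
Let $R=\ell(t)\le R_*(t)$, so that $M(t,R)\le R^{1-\nu}$. Put $g(t')=\int_{r\le R}(\fp^2+\fu^{p+1})$. Since $|\nabla\fu|\ls\fp$,
\[
\sup_{r\le R}\fu^2\ls g\log R+(g/R^2)^{2/(p+1)} .
\]
The mean of this over $|t'-t|\le R$ is $O(R^{-\nu}\log R)$, because $\nu<4/q$. Since $\nu q>2$, the integral of $\sup_{r\le R}\fu^q$ over these times is $O(R^{-\delta})$.

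Apply the energy inequality on cones, with Gronwall's lemma, to $U$ and to $\Delta_hU$ for $|h|\le1$. Start at a time within $R/10$ of $t$ where the energy in $r\le R$ is at most a multiple of its mean. For $|t'-t|\le R/10$, the energies in $r\le R/2$ are then $O(R^{2-\nu}\log R)$ and $O(R^{-\nu})$, respectively. The differences of the coefficients are harmless since $R\le T$.

The $H^1$ norms of the $\Delta_hU$ control $\nabla U$ in $L^2$. Using $|\nabla\fu|\ls[\nabla U]$, we obtain
\[
\fu^2+\jb r\fp^2\ls\ell^{-\nu}\log\ell\quad\text{in the inner region.}
\]
Interpolation with \eqref{size} gives \eqref{in}, because $\nu q/2>1$ and $\nu(q-\frac12)>1$. Then \eqref{all} follows from \eqref{in} and \eqref{size}.
\end{proof}

\subsection{An interaction inequality}
The next lemma is a Klein-Gordon version of the interaction estimates of Bony \cite{Bo}, Planchon and Vega \cite{PV}, and Colliander, Grillakis and Tzirakis \cite{CGT}. Its determinant form is in the spirit of Serre \cite{Se}. Reading it as smallness in a locally chosen frame follows \cite{Do}, and using it to control the errors in conservation laws follows Ifrim and Tataru \cite{IT}.

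Let $s=\int c\,dt$. Choose $k_0$ on $\R^2$ with integral one and compact Fourier support, such that $k_0\sim\jb\cdot^{-N_0}$ and $|\pa^jk_0|\ls k_0$. Here $N_0$ is large compared with the exponents in Lemma \ref{Lloc}. Let $S$ be convolution in $(s,r)$ with $\epsilon_0^2k_0(\epsilon_0\,\cdot)$, where $\epsilon_0$ is a small constant.

Let $w(t,r)$ be vector-valued and $\cF_w(t,r)\ge0$, both compactly supported in $I\times\R$. Put $h=w_{tt}-c^2w_{rr}+w$, $w_0=w_t$, $w_1=cw_r$, and
\begin{gather*}
\Theta_{ij}=S(w_i\cdot w_j),\qquad n=S(|w|^2+2\cF_w),\qquad e=\tfrac12(\Theta_{00}+\Theta_{11}+n),\\
d_0=c^{-1}(h\cdot w_t+\pa_t\cF_w)+\dot c\,|w_r|^2,\qquad d_1=h\cdot w_r+\pa_r\cF_w+c^{-1}\dot c\ w_t\cdot w_r,\\
E=\sup_s\|e\|_{L^1_r},\qquad\mu(s)=\|e\|_{L^\infty_r}+\|\Theta_{01}\|_{L^1_r}.
\end{gather*}

\begin{lemma}\label{Lint}
Suppose that $\frac12h\cdot w+\frac54\cF_w\le d_2+|w|H$, with $d_2,H\ge0$. Then
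\begin{multline*}
\int\det\Theta\,dr\,ds\ls E\sup\mu+E\|Sd_1\|_{L^1_{s,r}}\\
+\int\mu\big(\|Sd_0\|_{L^1_r}+\|Sd_2\|_{L^1_r}\big)ds+E\int\|(SH^2)^{1/2}\|_{L^1_r}^2ds .
\end{multline*}
\end{lemma}

The proof is in Appendix \ref{AB}. We apply the lemma on an annulus of dyadic radius $R\ge1$.

Let $\zeta$ be the product of a cutoff in $r/R$, which is $1$ on $[\frac12,4]$ and supported in $[\frac14,8]$, and a cutoff in $t$, which is supported in $I$ and is $1$ at distance one from the endpoints. When $w$ involves $U$ itself we include a third factor $\chi_R(t)$. It is $1$ where $\ell\le20R$, is supported where $\ell\ls R$, and has derivatives $O(R^{-2})$.

Put $w_Z=\zeta\sqrt r\,Z$ and $\cF_{w_Z}=\zeta^2r\kappa\cF_Z$, according to the following table. In the second row, $Z$ is the radial component of $\phi$.
\[
\begin{array}{c|cccccc}
Z&f_Z&\cF_Z&D^Z&\fa&\fa_1&\fn\\\hline
U&f(U)&F(U)&0&\fu&\fp+\fu/R&\fu^{p+1}\\
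\phi&\pa_rQf(U)&0&D^\phi&\fp&\fq&\fu^q\fp^2\\
\psi&Pf(U)&\cF&D^\psi&\fp&\ff&\fu^q\fp\ff
\end{array}
\]
By Lemma \ref{Lloc},
\[
h=-\zeta\sqrt r\,\kappa f_Z+h',\qquad h'\prec\sqrt R\,(\fa_1/R+\eps\fa),\qquad w,w_t\prec\sqrt R\,\fa,\qquad w_r\prec\sqrt R\,\fa_1 .
\]
Moreover $h\cdot\pa w+\pa\cF_w=-\zeta^2r\kappa D^Z_\pa+h'\cdot\pa w$, up to a term $\prec_1R\,\fw\fn$.

We estimate $S(\zeta^2r\kappa D^Z)$ in $L^1$ by duality. The test function is then $\zeta^2$, times slowly varying factors, times a bounded function of $(s,r)$ with frequencies $O(\epsilon_0)$. Near any point of the annulus, $(s,r)$ is affine up to quadratic errors with coefficient $O(R^{-1}+T^{-1})$. So \eqref{transfer} applies.

Write $\|\cdot\|$ for the $L^2_x$ norm on $R/4\le r\le8R$, set to zero outside the time support of $\zeta$. Take $d_2=|h'||w|$. We obtain
\begin{equation}\label{d1}
\|Sd_1\|_{L^1}\ls\iint(|\bar D^Z_x|+\fw\fn)+\int\big(R^{-1}\|\fa_1\|^2+\eps\|\fa\|\|\fa_1\|\big)dt
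\end{equation}
and
\begin{equation}\label{d0}
\begin{gathered}
\|Sd_0\|_{L^1_r}+\|Sd_2\|_{L^1_r}\ls R^{-1}\|\fa\|\|\fa_1\|+\beta(s),\\
\int\beta\ls\iint(|\bar D^Z_t|+\fw\fn)+\sup\|\fa\|^2 .
\end{gathered}
\end{equation}
For $Z=U$, the integral of $\fw\fn$ is only over the support of $\zeta$. Here and below, bounds at fixed $s$ hold up to convolution in $s$ with an integrable kernel. This does not affect the norms that we take.

Finally, the determinant measures the defect. Let $w$ be $w_U$ or $(w_\phi,w_\psi)$, and let $R\le r_0<2R$. In the first case assume that $z_0$ is in the outer region. Let $R\fd_0^2\le R\fz_0^2$ be the eigenvalues of $\Theta$ at $z_0$. Then
\[
\fb_Z=R^{-1}(\det\Theta)^{1/2}
\]
is a defect of $Z=U$ or $Z=\Phi$, respectively. Indeed, passing from polar to Cartesian components and freezing $c$ costs a factor $\fw$. Where $\zeta\ne1$ we have $\fw(z_0)\jb{z-z_0}^2\gtrsim1$. For $r_0<1$ we may take $\fb_\Phi=0$.

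\subsection{Proof of Proposition \ref{Perr}}\

\emph{Step 1: the defect of $U$.}
Take $w=w_U$. We can take $H=0$, since $\frac12f(U)\cdot U\ge\frac54F(U)$. The radial Sobolev inequality gives $R\fu^2\ls\|\fa_1\|$ on the annulus. So by \eqref{size} and Lemma \ref{Lmor},
\[
E\ls1,\qquad\mu\ls\|\fa_1\|\ls G^{1/2},\qquad\int\|\fa_1\|^2dt\ls R^{1+\delta}G^{1/2}.
\]
Also $\|Sd_1\|_{L^1}\ls R^\delta G^{1/2}$ and $\int\beta\ls R^\delta$. Lemma \ref{Lint} gives $\int\det\Theta\ls R^\delta G^{1/2}$. Summing in $R$,
\begin{equation}\label{bU}
\iint_{\rm outer}r^{1-2\delta}\fb_U^2\ls G^{1/2}.
\end{equation}

\emph{Step 2: a first bound for the errors.}
We claim that
\begin{equation}\label{E2}
\iint|\bar D^\phi_\pa|+|\bar D^\psi_\pa|+\fw\fu^q\fp^2\ls G^{1/2}.
\end{equation}
The last term, and the inner region, are controlled by Lemmas \ref{Lmor} and \ref{Linner}. In the outer region we use \eqref{n1}. The term $\fk\fp\fb_U$ is bounded by Cauchy--Schwarz, \eqref{size} and \eqref{bU}. On an annulus,
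\[
\int\fk\fp\fu^{p+1}dx\ls R^{-2\delta}\sup\fu^2\,\|\fp\|\ls R^{-1-2\delta}\|\fa_1\|^2,
\]
which is summable by Step 1. Lastly $\fk\fw\fp\fu^2\ls(\Lambda+\eps)(\fp^2+\fu^{p+1})$.

\emph{Step 3: a Morawetz estimate for $\Phi$.}
Let $X_0$ be the vector field of Lemma \ref{Lmor}, with $\ell$ replaced by a large constant. Use it in \eqref{vir} with $Z=\psi$. The term of the wrong sign is absorbed, because $\psi$ is an admissible multiplier of $\nabla\psi$. By \eqref{transfer}, \eqref{abs} and \eqref{all},
\begin{equation}\label{H}
\mathcal H:=\iint\Lambda_0\ff^2\ls G+\iint\big(|\bar D_x^\psi|+\fw\fu^q\fp\ff\big).
\end{equation}
For $Z=\phi$ use $x/r$ plus a small multiple of $X_0$. Since $\phi=(x/r)\pa_rQU$, the field $x/r$ contributes $c^2(1-\frac14)r^{-3}|\phi|^2$, which is positive. With \eqref{E2} and \eqref{H} we get
$\iint\Lambda_0|\nabla\Phi|^2+r^{-3}|\phi|^2\ls G^{1/2}$. Also $\Lambda_0\fu^{2p}\ls\Lambda\fu^{p+1}$. Hence
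\begin{equation}\label{Q}
\iint\Lambda_0\fq^2\ls G^{1/2}.
\end{equation}

\emph{Step 4: the defect of $\Phi$.}
Take $w=(w_\phi,w_\psi)$. Now $E\ls G$ and $\mu\ls G^{1/2}\|\fq\|\ls G$. By \eqref{E2} and \eqref{Q}, the quantities $\|Sd_1\|_{L^1}$, $\int\beta$ and $R^{-1}\int\|\fq\|^2dt$ are $O(R^\delta G^{1/2})$. We can take $H\prec\sqrt R\,\fu^q\fp$, so that
\[
\|(SH^2)^{1/2}\|_{L^1_r}^2\ls R^{-1}\|\fu^q\|^2\|\fp\|^2\ls\|\Lambda^{1/2}\fp\|^2 .
\]
Here we used $\|\fu^q\|\ls\sup\fk$ if $\ell\le32R$, and \eqref{in} otherwise. Lemma \ref{Lint} gives
\begin{equation}\label{bPhi}
\iint\jb r^{1-2\delta}\fb_\Phi^2\ls G^{3/2}.
\end{equation}

\emph{Step 5: the cubic errors.}
By \eqref{n3}, \eqref{all}, \eqref{Q} and \eqref{bPhi},
\begin{equation}\label{Ds}
\iint|\bar D^{\rm s}|\ls G^\delta G^{3/4}G^{1/4}+G^{\frac12+\delta}G^{1/2}\ls G^{1+\delta}.
\end{equation}
In the same way, with Lemma \ref{Lmor} in place of \eqref{Q}, the right side of \eqref{n2} has integral $O(G^{1+\delta})$ over the outer region. In the inner region, \eqref{in} gives
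$\fk\fp^2\ff\ls G^\delta(\Lambda_0\ff^2+G^{1/2}\Lambda\fp^2)$. Therefore
\begin{equation}\label{Dc}
\iint|\bar D^\psi_x|+|\bar D^{\rm c}|\ls G^{1+\delta}+G^\delta\mathcal H .
\end{equation}
By \eqref{all}, $\iint\fw\fu^q\fp\ff\ls G^{3/2}+(G^{1+\delta}\mathcal H)^{1/2}$. So \eqref{H} closes, and
\begin{equation}\label{HG}
\mathcal H+\iint\big(|\bar D_x^\psi|+\fw\fu^q\fp\ff\big)\ls G .
\end{equation}

\emph{Step 6: fast waves on a slow background.}
Take $w=(w_U,G^{-1/4}w_\psi)$ and $\cF_w=\cF_{w_U}+G^{-1/2}\cF_{w_\psi}$. Since $G^{-1/2}\|\fp\|\|\ff\|\ls\|\fp\|$, and by \eqref{E2} and \eqref{HG}, all bounds of Step 1 remain true. This time $H\prec G^{-1/4}\sqrt R\,(\fu^q\ff+\fk\fp^2)$, and
\[
\int\|(SH^2)^{1/2}\|_{L^1_r}^2ds\ls G^{-1/2}R^{-1}\int\big(\|\ff\|^2+G\|\fp\|^2\big)dt\ls R^\delta G^{1/2}.
\]
Let $\Theta^U,\Theta^\psi$ be the matrices of $w_U,w_\psi$, and define $\fb\ge0$ by
\[
R^2\fb^2=\Theta^U_{00}\Theta^\psi_{11}+\Theta^U_{11}\Theta^\psi_{00}-2\Theta^U_{01}\Theta^\psi_{01}\le G^{1/2}\det\Theta .
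\]
Lemma \ref{Lint} gives
\begin{equation}\label{bmix}
\iint_{\rm outer}r^{1-2\delta}\fb^2\ls G .
\end{equation}
The quantity $R^2\fb^2$ is the average, in two independent variables, of
$|(w_U)_0\otimes(w_\psi)_1-(w_U)_1\otimes(w_\psi)_0|^2$. So at an outer base point we have, on $\R^3\times\R^3$,
\begin{equation}\label{tensor}
\dot U\otimes\pa_{x_1}\psi-\pa_{x_1}U\otimes\dot\psi\prec\fb+\fw\fu\ff .
\end{equation}

Let $|\cdot|_\eta$ be the $L^2$ norm with weight $\jb{\eta(z-z_0)}^{-N_1}$, where $N_1$ is large. Put
\[
\fu_0=|Q_\eta\dot U|_\eta+\fu^p+\fp/T,\qquad\ff_0=|\pa_{x_1}\psi|_1+\ff/R+\fu^q\fp+\fp/T\ls\ff .
\]
By \eqref{half} and radial symmetry, these numbers satisfy the last hypothesis of Proposition \ref{Pnull}. For the same reasons,
\[
|\dot\psi|_1\le C\ff_0,\qquad|\pa_{x_1}Q_\eta U|_\eta\le C\eta|Q_\eta\dot U|_\eta+C_\eta(\fu^p+\fp/T),
\]
with $C$ independent of $\eta$. Apply $Q_\eta$ to the first variable in \eqref{tensor}, take norms, and fix $\eta$ small. This gives
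\[
\fu_0\ff_0\ls\fb+\fu\ff/R+\eps\fu\fp+\fu^p\fp .
\]
Hence
\[
\fk\fu_0\ff_0^2\ls\fk\ff\fb+\fu^q\ff^2/R+\eps\fu^q\fp^2+\fu^{2q}\fp^2 .
\]
By \eqref{bmix}, \eqref{HG} and \eqref{all}, this has integral $O(G^{1+\delta})$ over the outer region. In the inner region $\fu^q\ff^2\ls G^\delta\Lambda_0\ff^2$. Thus $\iint|\bar D^{\rm p}|\ls G^{1+\delta}$.

The proposition follows from this, \eqref{Ds}, \eqref{Dc}, \eqref{HG}, and \eqref{transfer} with $Y=1_I\kappa$. \qed

\subsection{Proof of Proposition \ref{P}}
We write $\simeq$ for equality up to $O(G^{1+\delta})$. Recall that on $I$ we have $\|N\|_2+\|f(U)\|_2\ls G^{q/2}$. Duhamel's formula gives $\|(\sT_n-1)U\|_2\ls\jb n^CG^{1/2}$.

With $\omega=\omega(t)$, Duhamel's formula also gives
\[
U(t+h)-U(t-h)=\frac{2\sin h\omega}\omega\dot U(t)+\int_{-h}^h\operatorname{sgn}(\tau)\frac{\sin(h-|\tau|)\omega}\omega\,g(t,\tau)\,d\tau,
\]
where $g=-N(t+\tau)+(c(t+\tau)^2-c(t)^2)\Delta U(t+\tau)$. Pair the integral with $N(t)$ and integrate over $I$. The second part of $g$ contributes $O(\jb h^CG^{(q+1)/2})$. In the first part, $\tau$ and $-\tau$ cancel after a shift in $t$. What remains are boundary terms and the variation of $\omega$, which contribute $O(\jb h^CG^q)$.

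Take $h=n\pi$ and sum with the coefficients $(-1)^nc_n$. Since $1-\omega^{-1}=a(\omega)/\omega+b$,
\begin{equation}\label{split}
\int_I(N,(1-\omega^{-1})\dot U)\,dt\simeq\iint\kappa f(U)\cdot AU+\iint\kappa f(U)\cdot b\dot U .
\end{equation}
We dropped the term with $W$, which is $O(T^{-1}G^{1/2})$. In the last integral, write $b=PbP$, commute $P$ with $\kappa$, and use \eqref{fast}. As $\|\cF\|_{L^1_x}\ls G^{(q+1)/2}$, that integral is $\simeq\iint\kappa(D^{\rm c}+D^{\rm p})$.

Now let $g$ be $U$ or $U^\theta$, and put $\Psi_g(t)=\frac1\pi\int\kappa(t,x)\int_t^{t+\pi}F(g)\,dt'dx$. Write
\[
f(g)\cdot(\sT_n-\sT_{-n})g=f(g)\cdot(\sT_ng-g)+f(g)\cdot(g-\sT_{-n}g),
\]
and shift $t$ by $n\pi$ in the second term. Since $f$ is odd, the integrand becomes
\[
(f(g)+f(\sT_ng))\cdot(\sT_ng-g)=2\,\pa_t\int_t^{t+n\pi}F(g)\,dt'+Z_F(g,\sT_ng).
\]
The shift costs $O(n^CG^{(q+1)/2})$. So does replacing $\int_t^{t+n\pi}F$ by $n\int_t^{t+\pi}F$ after an integration by parts. Using $\dot\kappa=-q\kappa/t$ and $2\pi\sum nc_n=1$, we find
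\begin{equation}\label{trap}
\iint\kappa f(g)\cdot Ag\simeq\Psi_g(t_2)-\Psi_g(t_1)+q\int_I\Psi_g\frac{dt}t+\iint\kappa\operatorname{Tr}(g).
\end{equation}

By the choice of $a$ and $\chi$ we have $(\pa_t-A)U^\theta=\pa_\theta U^\theta$. So the $\theta$-average of $f(U^\theta)\cdot AU^\theta$ is the time derivative of the $\theta$-average of $F(U^\theta)$. In particular that derivative is $O(G^{(q+1)/2})$ in $L^1_x$. Averaging \eqref{trap} over $\theta$ now shows that the average of $\iint\kappa\operatorname{Tr}(U^\theta)$ is $\simeq0$.

Since $\Psi_U\simeq\cP^*$, formulas \eqref{split} and \eqref{trap} give
\[
\int_I(N,(1-\omega^{-1})\dot U)\,dt\simeq\cP^*(t_2)-\cP^*(t_1)+q\int_I\cP^*\frac{dt}t+\iint\kappa(D^{\rm s}+D^{\rm c}+D^{\rm p}).
\]
The last term is $\simeq0$ by Proposition \ref{Perr}. Inserting this in \eqref{Kdot} proves \eqref{law}, with $\delta_0=\delta/4$. \qed

\appendix

\section{Approximation by plane waves}\label{AA}

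\begin{proof}[Proof of Lemma \ref{Lwave}]
Let $Y=U_+$ if $Z=U$. If $Z=\Phi$, let $Y=\omega_0^{-1}\pa_{x_1}U_+$, which is an admissible multiplier of $\Phi_+$. By radial symmetry $\pa_{x_2}U\prec\fp/\jb{r_0}$. So \eqref{half} and Lemma \ref{Lloc} give
\[
Y,\ \pa Y\prec\fz,\qquad\pa_{x_2}Y,\ \ (\pa_t+i\jb{D_1})Y,\ \ (e_1D_1-e_0\jb{D_1})Y\prec\fd .
\]

We first arrange that $(D_1-v\jb{D_1})Y\prec\fd$ with $0<|v|<1$. If $|e_0|<|e_1|$, start from $v=e_0/e_1$. Otherwise, up to signs, $e_0\ge e_1\ge0$. Then the symbol
\[
\frac{\jb\xi-\xi}{e_0\jb\xi-e_1\xi}=\frac{\jb\xi-\xi}{(e_0-e_1)\jb\xi+e_1(\jb\xi-\xi)}
\]
is admissible, uniformly in $e$, and we can start from $v=1$. We may change $v$ by $O(\fd/\fz)$. So we may assume that $v\neq0$, and that $\gamma=(1-v^2)^{-1/2}$ satisfies $\gamma^2\le2\fz/\fd$. If $|e_0|\le|e_1|/2$, we keep $\gamma\le2$.

Put $k=\gamma v$, so that $\jb k=\gamma$. We have the identity
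\[
\xi-k=\gamma^2\Big(1+v\frac{\xi-k}{\jb\xi+\gamma}\Big)(\xi-v\jb\xi).
\]
The middle factor is admissible, uniformly in $v$, and so is $(\jb\xi-\gamma)/(\xi-k)$. Hence $g=e^{-i(kx_1-\gamma t)}Y$ satisfies $\pa g\prec\gamma^2\fd$. In particular $(\pa_t+i\gamma)Y\prec\gamma^2\fd$, and so $Y\prec\fz/\gamma+\gamma\fd\ls\fz/\gamma$. All these bounds also hold for $mY$.

If $\gamma^3\le\fz/\fd$, put $\fs=\fz/\gamma$ and $\ft=\gamma^2\fd$. The Poincar\'e and Sobolev inequalities give a constant $\alpha=O(\fs)$ such that
\begin{equation}\label{pw}
m\big(Y-\alpha e^{i(kx_1-\gamma t)}\big)\prec_3\ft .
\end{equation}
If $\gamma^3>\fz/\fd$, put $\alpha=0$ and $\fs=\ft=(\fz^2\fd)^{1/3}$. On $\R^3$ we have the anisotropic inequality
\[
\|g\|_3^3\ls\|g\|_2^{3/2}\big(\|\pa_tg\|_2\|\pa_{x_1}g\|_2\|\pa_{x_2}g\|_2\big)^{1/2}.
\]
We apply it with a cutoff. Since $g,\pa_{x_2}g\prec\fz/\gamma\le\gamma^2\fd$, the right side is bounded by $(\fz/\gamma)^2\gamma^2\fd$. So \eqref{pw} holds again. This proves the lemma for $Z=U$.

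For $Z=\Phi$ put $\alpha_1=\gamma\alpha/(ik)$ and $Y_1=U_+-\alpha_1e^{i(kx_1-\gamma t)}$. Then $m\omega_0^{-1}\pa_{x_1}Y_1\prec_3\ft$, while $\pa_{x_2}Y_1$ and $(\pa_t+i\omega_0)Y_1$ are $\prec\fd$. Writing $P=P|D|^{-2}(D_1^2+D_2^2)$ gives $mPY_1\prec_3\ft$. Also $\pa(e^{it}QY_1)\prec\ft$, and the Poincar\'e inequality provides $\alpha_0$.
\end{proof}

\section{Proof of the interaction inequality}\label{AB}

\begin{proof}[Proof of Lemma \ref{Lint}]
Put $j=\Theta_{01}$, $\Pi=e-n$ and $\lambda=\frac12(\Theta_{00}-\Theta_{11}-n)$. Direct calculation gives
\begin{equation}\label{cons}
e_s-j_r=Sd_0,\qquad j_s-\Pi_r=Sd_1,\qquad e\Pi-j^2=\det\Theta+\lambda^2+\lambda n .
\end{equation}
Let $\mathcal B$ be the sum of the first three terms on the right side of the lemma. Differentiating $\int j(r)\int_{-\infty}^re\,dr'dr$ in $s$ gives $\int(e\Pi-j^2)\,dr\,ds\ls\mathcal B$.

By the equation for $w$,
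\[
\lambda=\tfrac14S\big[(\pa_t^2-c^2\pa_r^2)|w|^2\big]-\tfrac12S(h\cdot w)-S\cF_w .
\]
The first term is $\frac{c^2}4(\pa_s^2-\pa_r^2)S|w|^2$, up to an error of $L^1_{s,r}$ norm $O(T^{-1}|I|E)=O(E)$. Also $|\pa^2S\cF_w|\ls\epsilon_0^2S\cF_w$. So for small $\epsilon_0$, up to that error,
\[
\lambda\ge\tfrac{c^2}4(\pa_s^2-\pa_r^2)n-Sd_2-n^{1/2}(SH^2)^{1/2}.
\]
Multiply by $n$ and integrate by parts. We get
\begin{equation}\label{B1}
\int\Big(\det\Theta+\lambda^2+\frac{c^2}4(n_r^2-n_s^2)\Big)\ls\mathcal B+\int n^{3/2}(SH^2)^{1/2}.
\end{equation}

It remains to find the sign of $n_r^2-n_s^2$. Put $d=|Sd_0|+|Sd_1|$. We claim that
\begin{equation}\label{B2}
n_r^2-n_s^2\ge\frac1C\,\frac ne\,n_r^2-C\big(\epsilon_0^2\det\Theta+\epsilon_0^2\lambda^2+|\pa\lambda|^2+nd\big),
\end{equation}
with $C$ independent of $\epsilon_0$. Since $|\pa n|\ls\epsilon_0n$ and $n\le2e$, this is clear where $|\lambda|\ge n/4$.

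Consider a point where $|\lambda|<n/4$. Put $\pa_\pm=\pa_s\pm\pa_r$ and $w_\pm=w_0\pm w_1$, and define $\Theta_{\pm\pm}$ accordingly. By reflection we may assume $\Theta_{--}\ge\Theta_{++}$. Since $\Theta_{+-}=n+2\lambda\ge n/2$, the number $\theta=\Theta_{+-}/\Theta_{--}$ satisfies $n/e\ls\theta\le1$. Freeze $\theta$ and put $g=w_+-\theta w_-$. At our point $S|g|^2=4\det\Theta/\Theta_{--}$, while everywhere
\[
\Theta_{++}=\theta(n+2\lambda)+S\big(|g|^2+\theta g\cdot w_-\big).
\]
By \eqref{cons}, $\pa_+n+\pa_-\Theta_{++}=2Sd_0+2Sd_1$. Hence at our point
\[
\pa_+n=-\theta\,\pa_-n+O\Big(\theta|\pa\lambda|+\epsilon_0\theta(\det\Theta)^{1/2}+\epsilon_0\frac{\det\Theta}{\Theta_{--}}+d\Big).
\]
Multiply by $-\pa_-n$ and use $|\pa n|\ls\epsilon_0n\ls\epsilon_0\Theta_{--}$. This bounds $n_r^2-n_s^2$ from below by $\frac\theta2(\pa_-n)^2$, minus the errors in \eqref{B2}. Multiplying instead by $\theta\pa_+n$ bounds $\theta(\pa_+n)^2$ by a multiple of $\theta(\pa_-n)^2$, plus the same errors. This proves \eqref{B2}.

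By the Fourier support of $S$, $\int|\pa\lambda|^2\ls\epsilon_0^2\int\lambda^2$. Also $\int nd\ls\mathcal B$, because $n\ls\mu\ls E$. For small $\epsilon_0$, \eqref{B1} and \eqref{B2} therefore give
\[
\int\Big(\det\Theta+\frac ne\,n_r^2\Big)dr\,ds\ls\mathcal B+\int\|n\|_{L^\infty_r}^{3/2}\|(SH^2)^{1/2}\|_{L^1_r}ds .
\]
Finally
\[
\|n\|_{L^\infty_r}^{3/2}\ls\int n^{1/2}|n_r|\,dr\le E^{1/2}\Big(\int\frac ne\,n_r^2\,dr\Big)^{1/2},
\]
and Young's inequality completes the proof.
\end{proof}

\end{document}
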